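# Multicut Below the Logarithmic Barrier: Structure and Algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Multicut problem asks for a lightest set of edges whose removal separates given pairs of terminals in an undirected graph. For $n$ nodes and $k$ terminals, the best known approximation ratio has been $O(\log k)$ since the work of Garg, Vazirani and Yannakakis (STOC'93). We give a deterministic algorithm that, for all fixed $\varepsilon,\gamma>0$, achieves
i) ratio $\varepsilon\ln k$ in quasi-polynomial time;
ii) ratio $O(\sqrt{\log k})$ in time $\exp(k^\gamma)\,\mathrm{poly}(n)$; and
iii) ratio $o(\log k)$ in polynomial time if $\log k\le(\log n)^{o(1)}$.
Hence neither Multicut nor weighted Correlation Clustering is $\Omega(\log n)$-hard to approximate, unless NP has quasi-polynomial time algorithms. A polynomial time $o(\log n)$-approximation for all $k$ remains open.

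As in the analysis of Approximate Spectral Clustering by Kolev and Mehlhorn (ESA'16), we compare cluster indicators with bottom eigenvectors. Their analysis assumes an eigenvalue gap. We show that in every graph a suitable gap can be created by reweighting.

## 1 Introduction

Let $G=(V,E,w)$ be an undirected graph with $n$ nodes and nonnegative edge weights, and let $\partial(S)$ be the weight of the edges leaving $S\subseteq V$. We are given *demand pairs* of distinct nodes. Their endpoints form the set $T$ of *terminals*, and $k$ denotes an upper bound on $|T|$ with $3\le k\le n$. A set of nodes is *admissible* if it contains no demand pair. The *cost* of a partition $\mathcal P$ of $V$ is $\frac12\sum_{P\in\mathcal P}\partial(P)$. The Multicut problem is to find a partition attaining

$$\mathrm{OPT}\overset{\rm def}{=}\min\{\mathrm{cost}(\mathcal P):\text{ every cluster of }\mathcal P\text{ is admissible}\}.$$

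It is equivalent to minimizing disagreements in Correlation Clustering on general weighted graphs [DEFI06].

#### Hardness and Approximation

Garg, Vazirani and Yannakakis [GVY96] gave an $O(\log k)$-approximation and showed that their linear program cannot do better. Semidefinite programming later reduced the ratio to $O(\sqrt{\log n})$ for Sparsest Cut [ARV09] and Min UnCut [ACMM05]. For Multicut, the natural semidefinite program has integrality gap $\Omega(\log n)$ [ACMM05].

Every constant factor is hard under the Unique Games Conjecture [CKK+06, KV15], a proof of which was announced recently [Ope26]. For the related $0$-Extension problem, an almost tight hardness result has appeared [CZ26]. For Multicut, the following questions have remained open.

- **Q1.** Is there a constant $c>0$ such that ratio $c\ln n$ is NP-hard, as it is for Set Cover?
- **Q2.** Can ratio $O(\sqrt{\log k})$ be reached in subexponential time?
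- **Q3.** Can polynomial time beat $\log k$ for values of $k$ beyond the reach of exhaustive search?

#### Prior Work

Trying all partitions of $T$ and applying a Multiway Cut algorithm [DJP+94] gives a constant ratio in time $k^{O(k)}\mathrm{poly}(n)$. To our knowledge, no ratio $o(\log k)$ was known for general instances, even in time $\exp(k^{0.99})\,\mathrm{poly}(n)$.

The closest result is the subexponential algorithm of Arora, Barak and Steurer [ABS15]. They cut a graph into pieces with few small eigenvalues and enumerate the corresponding eigenspaces, a technique due to Kolla and Tulsiani (see [Kol11]). For Multicut, they remove an $\varepsilon^{\Omega(1)}$ fraction of the edges if the optimum removes an $\varepsilon$ fraction. The resulting ratio grows polynomially in $1/\varepsilon$. Arora, Ge and Sinop [AGS13] combined eigenspace enumeration with flows to approximate Sparsest Cut, under the assumption that small sets expand well.

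#### Our Contribution: An Overview

We prove one trade-off between ratio and running time, valid for all instances. It answers Q2 and Q3 affirmatively. It answers Q1 negatively, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.

### 1.1 Notation

#### Normalized Graphs

Sums $\sum_{uv}$ range over unordered pairs of distinct nodes, and $\chi_S$ is the indicator vector of $S$. For a vector $\eta$ we write $\eta(S)=\sum_{u\in S}\eta_u$. A graph is *normalized* if it has between $2$ and $n$ nodes, $w_{uv}>0$ for all pairs, and $\sum_{uv}w_{uv}\le n^2$. Section 3.4 reduces Multicut to normalized graphs with $\mathrm{OPT}\le1$.

As is customary, we treat eigendecompositions and semidefinite programs as exactly solvable in polynomial time. We suppress the polynomial dependence on the encoding length of the weights.

#### Weighted Embeddings

Let $\eta$ be a probability vector on $V$ whose support $U$ has at most $k$ nodes. A *weighted embedding* $(p,\mathcal F)$ consists of a linear subspace $\mathcal F\subseteq\mathbb R^U$ and a positive vector $p\in\mathbb R^V$ such that $\nu_u\overset{\rm def}{=}\eta_up_u$ is a probability vector. Its dimension is $\dim\mathcal F$.

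We use the inner product $\langle g,h\rangle_\nu=\sum_{u\in U}\nu_ug_uh_u$, with norm $\|\cdot\|_\nu$ and distance $\mathrm{dist}_\nu$. Coordinates outside $U$ are ignored. The weighted boundary of $S$ is

$$\partial_p(S)\overset{\rm def}{=}\sum_{uv}w_{uv}\,|p_u\chi_S(u)-p_v\chi_S(v)|.$$

Fix a parameter $r\in[1,\ln k]$ and let $\beta\overset{\rm def}{=}54\ln k/\sqrt r$. A cluster $P$ with $\nu(P)>0$ is *visible* in $(p,\mathcal F)$ if

$$1)\ \ \mathrm{dist}_\nu(\chi_P,\mathcal F)^2\le\frac{\nu(P)}{100}\qquad\text{and}\qquad 2)\ \ \partial_p(P)\le\beta\cdot\nu(P).$$

### 1.2 Our Contribution

The main theorem has a structural part, which does not refer to demands, and an algorithmic part.

**Theorem 1.** *There is an absolute constant $C$ such that the following holds for all $r\in[1,\ln k]$, with $K\overset{\rm def}{=}(e\ln k/r)^{Cr}$.*

*a) (Existence of a Good Embedding) Given a normalized graph and a probability vector $\eta$ supported on at most $k$ nodes, one can compute in polynomial time a list of weighted embeddings of dimension at most $K$ with the following property. Every partition of cost at most $1$ has a cluster that is visible in some embedding of the list.*

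*b) (An Approximation Algorithm) A deterministic algorithm computes, for every Multicut instance, a solution of cost*

$$O\!\left(\frac{\ln k}{\sqrt r}\right)\cdot\mathrm{OPT}\qquad\text{in time}\qquad K^{O(K)}\cdot\mathrm{poly}(n).$$

**Corollary 2.** *Fix $\varepsilon,\gamma>0$ and let $k$ be sufficiently large. Multicut can be approximated*

1. *within $\varepsilon\ln k$ in time $\exp\big((\ln k)^{O(1/\varepsilon^2)}\big)\,\mathrm{poly}(n)$;*
2. *within $O(\sqrt{\log k})$ in time $\exp(k^\gamma)\,\mathrm{poly}(n)$;*
3. *in polynomial time, within $O(\sqrt{\log k})$ if $k\le(\log n)^{O(1)}$, and within $o(\log k)$ if $\log k\le(\log n)^{o(1)}$.*

*Items 1 and 2 also hold for weighted Correlation Clustering, with $n$ in place of $k$.*

Item 1 with $k=n$ gives the answer to Q1, even for quasi-polynomial reductions. By item 2, under the Exponential Time Hypothesis no polynomial time reduction proves hardness for any ratio $\omega(\sqrt{\log n})$.

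#### Remarks

Min UnCut reduces to Multicut, and item 2 matches the ratio of [ACMM05] for that special case. Our proof gives $C$ of order $10^8$, so the results are purely asymptotic. For $k=n^{\Omega(1)}$ we do not improve on [GVY96] in polynomial time.

### 1.3 Our Techniques

Kolev and Mehlhorn [KM15], refining Peng, Sun and Zanetti [PSZ17], analyze Spectral Clustering through a Frobenius error that can be read in two ways. Read by rows, it says that embedded nodes are close to the points representing their clusters. Read by columns, it says that indicator vectors and bottom eigenvectors span nearly the same space. An *average* over the clusters controls this error. The error stays small when the embedding is replaced by an *approximate* one, and a small error forces a large *volume overlap* with the optimal clusters.

#### Our Analytical Approach

We also compare indicator vectors with bottom eigenvectors, but start from the vectors $x_u$ of a semidefinite relaxation.

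First, we replace them by an approximate embedding $y_u$ that is row by row close to $x_u$ and varies slowly along edges. Second, we reweight the graph so that its Laplacian has at most $K$ small eigenvalues. The Power method guides this reweighting.

The columns of $y$, and hence those of $x$, are then close to the bottom eigenspace. If no cluster of a given partition is visible, this yields an inequality that moves the relaxation towards that partition, as in round-or-cut algorithms [CFLP00]. This proves Part (a) in Section 2.

In Section 3, we enumerate the eigenspace to find a set with large volume overlap with an optimal cluster. A linear program turns it into an admissible set of small boundary. Such sets are then combined into a multicut.

## 2 Structural Result

Throughout this section, the graph is normalized and $\eta$ is fixed.

### 2.1 Notation

For a symmetric matrix $X$ indexed by $V$, let $d_X(u,v)=2-2X_{uv}$. Let $\mathcal X$ be the closed convex set of positive semidefinite matrices $X$ with unit diagonal such that

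$$d_X\text{ satisfies the triangle inequality}\qquad\text{and}\qquad\sum_{uv}w_{uv}\,d_X(u,v)\le2.$$

It contains $\sum_{P\in\mathcal P}\chi_P\chi_P^{\mathrm T}$ for every partition $\mathcal P$ of cost at most $1$. In particular, it contains the all-ones matrix.

For $X\in\mathcal X$, choose vectors $x_u\in\mathbb R^n$ with Gram matrix $X$, so that $d_X(u,v)=\|x_u-x_v\|^2$. Define

$$\ell_{uv}=d_X(u,v)+n^{-2}\qquad\text{and}\qquad\pi_u=\sum_{v\ne u}w_{uv}\ell_{uv}.$$

Then $\pi_u>0$ and $\pi(V)\le6$. For a positive vector $f\in\mathbb R^V$, define the quadratic form

$$\mathcal E_f(g)=\frac1{\ln k}\sum_{uv}\frac{w_{uv}}{\ell_{uv}}\,f_uf_v\,(g_u-g_v)^2.$$

We write $\mathcal E$ when $f$ is the all-ones vector.

Suppose that $\nu_u=\eta_uf_u^2$ sums to $1$. For $g\in\mathbb R^U$, let $\mathcal D_f(g)$ be the minimum of $\mathcal E_f$ over all extensions of $g$ to $V$. A Schur complement of a graph Laplacian is again a graph Laplacian. Hence $\mathcal D_f(g)=\sum_{uv}c_{uv}(g_u-g_v)^2$ for some weights $c_{uv}\ge0$ on pairs in $U$. Let $L_f$ be the operator on $\mathbb R^U$ that is self-adjoint for $\langle\cdot,\cdot\rangle_\nu$ and satisfies $\langle g,L_fg\rangle_\nu=\mathcal D_f(g)$.

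### 2.2 Technical Insights

The first insight is that a small perturbation makes the embedding Lipschitz with respect to $d_X$.

**Lemma 3 (Approximate Embedding).** *For $X\in\mathcal X$ and $\delta>0$, there are vectors $y_u\in\mathbb R^n$, $u\in V$, such that*

$$\|y_u-x_u\|\le\delta\quad(u\in U)\qquad\text{and}\qquad\|y_u-y_v\|\le\frac{\sqrt{2\ln k}}{\delta}\,d_X(u,v)\quad(u,v\in V).$$

The second insight replaces the gap assumption of [PSZ17, KM15].

**Lemma 4 (Reweighting Creates a Gap).** *For $X\in\mathcal X$, one can compute in polynomial time a positive vector $f$ with $\sum_u\eta_uf_u^2=1$ such that*

$$\mathcal E(f)\le\frac{7\ln k}{r}\qquad\text{and}\qquad\sum_u\pi_uf_u^2\le7,$$

*and such that, for every $\Theta\ge0$, the operator $L_f$ has at most $(e\ln k/r)^{(4\Theta+6)r}$ eigenvalues in $[0,\Theta]$, counted with multiplicity.*

We prove these lemmas in Sections 2.4 and 2.5. We now combine them.

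For a weighted embedding $(p,\mathcal F)$, let $R$ be the symmetric matrix of the quadratic form $g\mapsto\mathrm{dist}_\nu(g,\mathcal F)^2$ on $\mathbb R^V$. Then

$$\mathrm{Tr}(RY)=\sum_j\mathrm{dist}_\nu(g_j,\mathcal F)^2\qquad\text{whenever }Y=\sum_jg_jg_j^{\mathrm T}.\tag{1}$$

Since $0\preceq R\preceq\mathrm{diag}(\nu)$, we have $\|R\|_F\le\mathrm{Tr}(R)\le1$.

**Lemma 5 (Columns are Close to the Eigenspace).** *For $X\in\mathcal X$, one can compute in polynomial time a weighted embedding of dimension at most $K$ with*

$$\mathrm{Tr}(RX)\le\frac1{400},\qquad\sum_{uv}w_{uv}|p_u-p_v|\le\frac{10\ln k}{\sqrt r},\qquad\sum_{uv}w_{uv}\ell_{uv}\min\{p_u,p_v\}\le\frac72.$$

*Proof.* Set $\delta=1/40$, $\Theta=7/\delta^4$ and $C=4\Theta+6$. Take $f$ from Lemma 4 and put $p_u=f_u^2$. Let $\mathcal F$ be spanned by the eigenvectors of $L_f$ with eigenvalue at most $\Theta$. Then $\dim\mathcal F\le K$.

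The third inequality follows from $\min\{p_u,p_v\}\le f_uf_v$ and

$$\sum_{uv}w_{uv}\ell_{uv}f_uf_v\le\frac12\sum_u\pi_uf_u^2\le\frac72.\tag{2}$$

The second follows from Cauchy–Schwarz:

$$\Big(\sum_{uv}w_{uv}|f_u^2-f_v^2|\Big)^2\le\ln k\cdot\mathcal E(f)\cdot\sum_{uv}w_{uv}\ell_{uv}(f_u+f_v)^2\le\frac{7\ln^2k}{r}\cdot14.$$

For the first, take $y$ from Lemma 3. Let $x^{(j)},y^{(j)}\in\mathbb R^V$ be the columns of the matrices with rows $x_u$ and $y_u$. By Lemma 3 and (2),

$$\sum_j\mathcal E_f(y^{(j)})=\frac1{\ln k}\sum_{uv}\frac{w_{uv}}{\ell_{uv}}f_uf_v\|y_u-y_v\|^2\le\frac2{\delta^2}\cdot\frac72.$$

Expanding in eigenvectors shows that $\mathrm{dist}_\nu(g,\mathcal F)^2\le\mathcal D_f(g|_U)/\Theta\le\mathcal E_f(g)/\Theta$ for all $g\in\mathbb R^V$. Hence $\sum_j\mathrm{dist}_\nu(y^{(j)},\mathcal F)^2\le\delta^2$. Passing from columns to rows gives

$$\sum_j\|x^{(j)}-y^{(j)}\|_\nu^2=\sum_{u\in U}\nu_u\|x_u-y_u\|^2\le\delta^2.$$

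Since $X=\sum_jx^{(j)}(x^{(j)})^{\mathrm T}$, equation (1) and the triangle inequality yield $\mathrm{Tr}(RX)\le(2\delta)^2=1/400$. ∎

### 2.3 Proof of Structural Result

We prove Part (a) of Theorem 1. Given $X\in\mathcal X$ and its embedding from Lemma 5, define the affine function

$$\Phi(Y)=100\,\mathrm{Tr}(RY)+\frac1\beta\sum_{uv}w_{uv}\Big(|p_u-p_v|+\min\{p_u,p_v\}\,d_Y(u,v)\Big).$$

It has three properties.

1. We have $\Phi(X)\le1/2$. Indeed, $\ln k/\sqrt r\ge1$, so Lemma 5 gives $\Phi(X)\le1/4+13.5/54$.
2. The function $\Phi$ is $(100+n^2)$-Lipschitz in the Frobenius norm. This holds because $\|R\|_F\le1$, $\beta\ge54$, and $\ell_{uv}\ge n^{-2}$ implies $\sum_{uv}w_{uv}\min\{p_u,p_v\}\le7n^2/2$.
3. If no cluster of a partition $\mathcal P$ is visible, then $X^\ast=\sum_{P\in\mathcal P}\chi_P\chi_P^{\mathrm T}$ satisfies $\Phi(X^\ast)\ge1$.

For the third property, note that a pair inside a cluster contributes $w_{uv}|p_u-p_v|$ to $\sum_P\partial_p(P)$. A separated pair contributes $w_{uv}(p_u+p_v)=w_{uv}(|p_u-p_v|+2\min\{p_u,p_v\})$. Together with (1), this gives

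$$\Phi(X^\ast)=\sum_{P\in\mathcal P}\Big(100\,\mathrm{dist}_\nu(\chi_P,\mathcal F)^2+\frac{\partial_p(P)}\beta\Big)\ge\sum_{P\in\mathcal P}\nu(P)=1.$$

To build the list, let $X_0$ be the all-ones matrix. For $i=0,1,\dots,4n^2(100+n^2)^2$, add the embedding of $X_i$ to the list and let $\Phi_i$ be its affine function. If $\mathcal X_i=\{Y\in\mathcal X:\Phi_i(Y)\ge1\}$ is empty, stop. Otherwise let $X_{i+1}$ be the point of $\mathcal X_i$ nearest to $X_i$ in the Frobenius norm. Finding it is a semidefinite program.

Suppose that a partition of cost at most $1$ has no visible cluster in any listed embedding. By property 3, its matrix $X^\ast$ lies in every $\mathcal X_i$, so the loop does not stop early. As $X_{i+1}$ is a projection onto a convex set containing $X^\ast$, properties 1 and 2 give

$$\|X_i-X^\ast\|_F^2-\|X_{i+1}-X^\ast\|_F^2\ge\|X_i-X_{i+1}\|_F^2\ge\frac1{4(100+n^2)^2}.$$

Summing over $i$ contradicts $\|X_0-X^\ast\|_F^2\le n^2$. ∎

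### 2.4 Vectors $x_u$ and $y_u$ are Close

Lemma 3 is a pointwise form of the single-scale embedding theorems that stem from [ARV09]; see [Lee05]. We give a direct proof. It applies McShane's Lipschitz extension formula to a Gaussian projection, in the spirit of [JL84].

*Proof of Lemma 3.* Let $\Lambda=\sqrt{2\ln k}/\delta$, and let $\zeta$ be a standard Gaussian vector in $\mathbb R^n$. For $u\in V$ define

$$h_u(\zeta)=\max_{a\in U}\big\{\langle\zeta,x_a\rangle-\Lambda\,d_X(u,a)\big\}\qquad\text{and}\qquad y_u=\mathbb E[\zeta\,h_u(\zeta)].$$

The triangle inequality for $d_X$ gives $|h_u(\zeta)-h_v(\zeta)|\le\Lambda d_X(u,v)$ for every $\zeta$. Hence, for every unit vector $z$,

$$\langle z,y_u-y_v\rangle\le\Lambda d_X(u,v)\cdot\mathbb E|\langle z,\zeta\rangle|\le\Lambda d_X(u,v).$$

This proves the second claim.

Now let $u\in U$, and let $a(\zeta)$ be a maximizer in the definition of $h_u$. The function $h_u$ is Lipschitz and piecewise affine, with gradient $x_{a(\zeta)}$ almost everywhere. Gaussian integration by parts therefore gives $y_u=\mathbb E[x_{a(\zeta)}]$.

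For $a\in U$, let $e_a$ be the unit vector in the direction of $x_a-x_u$, or $0$ if $x_a=x_u$. Put $M(\zeta)=\max_{a\in U}\langle\zeta,e_a\rangle\ge0$. This is a maximum of at most $k$ centered Gaussians of variance at most $1$, so $\mathbb EM\le\sqrt{2\ln k}$. Comparing the maximizer with the candidate $u$, we get

$$\Lambda\|x_{a(\zeta)}-x_u\|^2\le\langle\zeta,x_{a(\zeta)}-x_u\rangle\le M(\zeta)\,\|x_{a(\zeta)}-x_u\|.$$

Thus $\|y_u-x_u\|\le\mathbb E\|x_{a(\zeta)}-x_u\|\le\mathbb EM/\Lambda\le\delta$. ∎

### 2.5 Spectral Properties of Operator $L_f$

We prove Lemma 4 by locally minimizing an energy with an entropy penalty. Such functionals are classical in the study of logarithmic Sobolev inequalities [Rot81]. The use of truncated random walks to count eigenvalues follows [GMT06, ABS15].

#### 2.5.1 Ground States

For a positive probability vector $q$ on $U$, let

$$Q_q(f)=\mathcal E(f)+\frac{\ln k}r\sum_{u\in V}\pi_uf_u^2+\frac1r\sum_{u\in U}\eta_uf_u^2\ln\frac1{q_u}.$$

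All three terms are nonnegative. Let $\mu(q)$ be the minimum of $Q_q(f)$ subject to $\sum_u\eta_uf_u^2=1$.

**Lemma 6.** *The minimum is attained by a positive vector $f$, which can be computed in polynomial time. With $\nu_u=\eta_uf_u^2$, every $g\in\mathbb R^V$ satisfies*

$$Q_q(fg)=\mu(q)\,\|g\|_\nu^2+\mathcal E_f(g),\tag{3}$$

*where $fg$ is the entrywise product.*

*Proof.* The matrix $H$ of $Q_q$ is positive definite, and its off-diagonal entries are negative. So a minimizer exists, and we may replace it by its entrywise absolute value. It solves the generalized eigenvalue problem $Hf=\mu(q)\,\mathrm{diag}(\eta)f$. If $f_u=0$, then $(Hf)_u<0$, which contradicts this equation. Hence $f$ is positive.

The identity

$$(f_ug_u-f_vg_v)^2=(f_u-f_v)(f_ug_u^2-f_vg_v^2)+f_uf_v(g_u-g_v)^2$$

gives $Q_q(fg)=(fg^2)^{\mathrm T}Hf+\mathcal E_f(g)$. The eigenvalue equation turns this into (3). ∎

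We call $f$ the *ground state* of $q$. There are two ways to decrease $\mu$.

**Lemma 7 (Updates).** *Let $f$ be the ground state of $q$, and regard $\nu$ as a vector on $U$.*

*(A) If $\|\nu-q\|_1>1/k$, then $\mu(\nu)\le\mu(q)-1/(2rk^2)$.*

*(B) Suppose that a nonzero $g\in\mathbb R^U$ with support $S$ satisfies*

$$r\cdot\frac{\mathcal D_f(g)}{\|g\|_\nu^2}\le\ln\frac1{2q(S)}-1.\tag{4}$$

*Then $q'=\frac12q+\frac1{2q(S)}\,q\chi_S$ satisfies $\mu(q')\le\mu(q)-1/r$.*

*Proof.* (A) We have $\mu(\nu)\le Q_\nu(f)=\mu(q)-\frac1r\sum_{u\in U}\nu_u\ln(\nu_u/q_u)$. By Pinsker's inequality, the sum is at least $\frac12\|\nu-q\|_1^2$.

(B) Let $\bar g$ be an extension of $g$ with $\mathcal E_f(\bar g)=\mathcal D_f(g)$. It vanishes on $U\setminus S$, and $q'_u\ge q_u/(2q(S))$ on $S$. By (3) and (4),

$$Q_{q'}(f\bar g)\le Q_q(f\bar g)-\frac{\|g\|_\nu^2}r\ln\frac1{2q(S)}\le\Big(\mu(q)-\frac1r\Big)\|g\|_\nu^2.$$

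Since $\sum_u\eta_u(f_u\bar g_u)^2=\|g\|_\nu^2$, the claim follows. ∎

#### 2.5.2 Analyzing the Power Method

Candidates for (4) come from the Power method for the operator $e^{-L_f}$. For $u\in U$ and $s\ge0$, let

$$g_{u,s}=\frac{e^{-sL_f}\chi_{\{u\}}}{\nu_u},\qquad a_u(s)=\|g_{u,s}\|_\nu^2,\qquad g^+_{u,s}=\max\Big\{g_{u,s}-\frac{a_u(s)}4,\,0\Big\}.$$

Let $\lambda_i$ be the eigenvalues of $L_f$, with $\nu$-orthonormal eigenvectors $\psi_i$. Then

$$a_u(s)=\sum_ie^{-2s\lambda_i}\psi_i(u)^2.\tag{5}$$

In particular, $a_u$ is positive, nonincreasing and log-convex. Moreover, $a_u(0)=1/\nu_u$ and $a_u'(s)=-2\mathcal D_f(g_{u,s})$.

**Lemma 8.** *The vector $g^+_{u,s}$ is nonzero. Its support $S$ satisfies $\nu(S)\le4/a_u(s)$, and*

$$\frac{\mathcal D_f(g^+_{u,s})}{\|g^+_{u,s}\|_\nu^2}\le-\frac{a_u'(s)}{a_u(s)}.$$

*Proof.* We drop the indices. The matrix $-L_f$ has nonnegative off-diagonal entries, is self-adjoint and annihilates constants. Hence $g\ge0$ and $\sum_v\nu_vg_v=1$. Markov's inequality now bounds $\nu(S)$.

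Entrywise, $(g^+)^2\ge g^2-ag/2$, so $\|g^+\|_\nu^2\ge a/2$. Truncation does not increase differences, so $\mathcal D_f(g^+)\le\mathcal D_f(g)=-a'/2$. ∎

*Proof of Lemma 4.* Let $\tau=\lceil2r\ln(\ln k/r)\rceil$. Start with the uniform vector $q$ on $U$ and repeat the following step. Compute the ground state. Apply update (A) if its hypothesis holds. Otherwise apply update (B) if some $g^+_{u,s}$ with $u\in U$ and integer $1\le s\le\tau$ satisfies (4). If neither applies, output $f$.

Testing with the all-ones vector shows that initially $\mu(q)\le7\ln k/r$. Since $\mu\ge0$, Lemma 7 allows at most $14k^2\ln k$ updates. The output satisfies $Q_q(f)\le7\ln k/r$, which gives both displayed inequalities of Lemma 4.

It remains to count eigenvalues. Fix $u\in U$ and consider the convex function

$$m(s)=\ln\frac{\nu_u\,a_u(s)}{\nu_u+1/k}.$$

Clearly $e^{m(s)}\le a_u(s)$. Also $e^{m(s)}\le k$, because $\nu_ua_u(s)\le1$.

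Let $1\le s\le\tau$ be an integer, and let $S$ be the support of $g^+_{u,s}$. Since (A) does not apply, Lemma 8 gives

$$q(S)\le\nu(S)+\frac1k\le5e^{-m(s)}.$$

Since (B) does not apply, Lemma 8 also gives

$$-r\,m'(s)>m(s)-\ln10-1\ge m(s)-4.$$

By convexity, $m(s-1)-m(s)\ge-m'(s)$. Therefore $m(s-1)-4\ge(1+1/r)(m(s)-4)$. Iterating, and using $m(0)\le\ln k$ and $\ln(1+1/r)\ge1/(2r)$, we obtain

$$m(\tau)\le4+e^{-\tau/(2r)}\ln k\le4+r.$$

This holds for every $u\in U$. By (5) and $|U|\le k$,

$$\sum_ie^{-2\tau\lambda_i}=\sum_{u\in U}\nu_ua_u(\tau)\le e^{4+r}\sum_{u\in U}\Big(\nu_u+\frac1k\Big)\le2e^{4+r}\le e^{6r}.$$

Hence at most $e^{6r+2\tau\Theta}$ eigenvalues lie in $[0,\Theta]$. The stated bound follows from $\tau\le2r\ln(e\ln k/r)$ and $e\ln k/r\ge e$. ∎

## 3 Analysis of the Multicut Algorithm

### 3.1 Volume Overlap Lemma

**Lemma 9 (Volume Overlap).** *Given a weighted embedding of dimension at most $K$, one can list subsets of $U$ in time $K^{O(K)}\mathrm{poly}(n)$ such that every visible cluster $P$ has a listed set $A$ with $\nu(A\triangle P)\le\nu(P)/5$.*

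*Proof.* Let $d=\dim\mathcal F$. If $d=0$, no cluster is visible. Otherwise fix a $\nu$-orthonormal basis of $\mathcal F$. Consider the $(20d+1)^d$ vectors $g$ whose coefficients are multiples of $1/(10d)$ in $[-1,1]$. List all their level sets $\{u\in U:g_u>\theta\}$.

Let $P$ be visible. The unit vector $h=\chi_P/\sqrt{\nu(P)}$ is within $1/10$ of its projection onto $\mathcal F$. That projection is within $1/10$ of one of the vectors $g$. Let $A$ be the level set of this $g$ at $\theta=1/(2\sqrt{\nu(P)})$. Every node of $U$ in $A\triangle P$ has $|g_u-h_u|\ge\theta$. Hence

$$\frac{\nu(A\triangle P)}{4\nu(P)}\le\|g-h\|_\nu^2\le\frac1{25}.\qquad∎$$

### 3.2 Finding an Admissible Cluster

The set $A$ may contain demand pairs and may have a large boundary. We correct both defects by a cut improvement step in the spirit of [AL08], with vertex cover constraints added.

**Lemma 10.** *Let the graph be normalized with $\mathrm{OPT}\le1$, and let $\eta$ be a probability vector supported on terminals. In time $K^{O(K)}\mathrm{poly}(n)$ one can find an admissible set $S$ with $\eta(S)>0$ and $\partial(S)\le5\beta\,\eta(S)$.*

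*Proof.* Consider each embedding $(p,\mathcal F)$ from Part (a) of Theorem 1 and each set $A$ that Lemma 9 lists for it. Name the nodes of each pair $uv$ so that $p_u\ge p_v$. Solve the linear program that minimizes

$$\Gamma(z)=\sum_{uv}w_{uv}\Big(p_v|z_u-z_v|+(p_u-p_v)z_u\Big)$$

over $z\in[0,1]^V$, subject to

$$z_a+z_b\le1\ \text{ for every demand pair }\{a,b\}\qquad\text{and}\qquad\sum_{u\in A}\nu_uz_u\ge\frac45\nu(A).$$

If the program is feasible, take an optimal $z$ and form the sets

$$S_{\theta,\sigma}=\{u:z_u>\theta,\ p_u>\sigma\},\qquad\theta\in[1/2,1],\ \sigma>0.$$

There are $O(n^2)$ such sets, and all are admissible because $\theta\ge1/2$. Among all sets formed with $\eta(S)>0$, output one that minimizes $\partial(S)/\eta(S)$.

By Part (a), some cluster $P$ of an optimal partition is visible in one of the embeddings. Take the set $A$ that Lemma 9 provides for $P$. Then $\nu(A\cap P)\ge\frac45\nu(P)$ and $\nu(A\setminus P)\le\frac15\nu(P)$, so $\nu(A\cap P)\ge\frac45\nu(A)$. Since $P$ is admissible, $\chi_P$ is feasible. Thus

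$$\Gamma(z)\le\Gamma(\chi_P)=\partial_p(P)\le\beta\nu(P).$$

For $p_u\ge p_v$, the rectangles $[0,z_u]\times[0,p_u]$ and $[0,z_v]\times[0,p_v]$ have a symmetric difference of area $p_v|z_u-z_v|+(p_u-p_v)z_u$. Therefore

$$\int_{1/2}^1\int_0^\infty\partial(S_{\theta,\sigma})\,d\sigma\,d\theta\le\Gamma(z)\le\beta\nu(P).$$

On the other hand,

$$\int_{1/2}^1\int_0^\infty\eta(S_{\theta,\sigma})\,d\sigma\,d\theta\ge\sum_{u\in A}\nu_u\Big(z_u-\frac12\Big)\ge\frac3{10}\nu(A)\ge\frac{\nu(P)}5>0.$$

Comparing the two integrals shows that some $S_{\theta,\sigma}$ has the required ratio. ∎

### 3.3 From Clusters to a Partition

We cover the terminals by multiplicative weights [You95] and then extract a partition from the cover. Similar steps appear in [KT02, BFK+14].

**Lemma 11.** *Suppose that, for every probability vector $\eta$ supported on terminals, an oracle returns an admissible set $S$ with $\eta(S)>0$ and $\partial(S)\le\alpha\,\eta(S)$. Then a multicut of cost at most $12\alpha$ can be found with $O(k\log k)$ oracle calls and polynomial additional time.*

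*Proof.* Let $J=\lceil\log_2k\rceil$. We choose sets $S_1,S_2,\dots$, and $c_u$ denotes the number of chosen sets that contain $u$. A terminal has weight $2^{-c_u}$ if $c_u<2J$, and weight $0$ otherwise. While the total weight $W$ is positive, call the oracle with the weights divided by $W$ and choose the returned set.

Each call increases $c_u$ for a terminal of positive weight, so there are at most $2Jk$ calls. A call multiplies $W$ by at most $1-\eta(S)/2$. Initially $W\le2^J$, and before the last call $W\ge2^{-2J}$. Hence the values $\eta(S)$ sum to at most $6J\ln2+1\le6J$, and

$$\sum_i\partial(S_i)\le6J\alpha.\tag{6}$$

The final counts satisfy

$$\sum_{j=J+1}^{2J}\partial(\{u:c_u\ge j\})\le\sum_{uv}w_{uv}|c_u-c_v|\le6J\alpha.$$

So one of these level sets, say $Z_0$, has $\partial(Z_0)\le6\alpha$. It contains all terminals, and each of its nodes lies in at least $J$ chosen sets. Its complement is admissible.

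It remains to partition $Z_0$. Let $b_{uv}$ be the number of chosen sets that separate $u$ and $v$. For $Z\subseteq V$ put $\rho_Z(u)=\sum_{v\in Z\setminus\{u\}}w_{uv}b_{uv}$. For every nonempty $Z\subseteq Z_0$,

$$\sum_iw(S_i\cap Z,\,Z\setminus S_i)=\frac{\rho_Z(Z)}2\le\frac1{2J}\sum_i\rho_Z(S_i\cap Z),$$

where $w(\cdot,\cdot)$ is the weight between two sets. Sets disjoint from $Z$ contribute to neither sum, and $\rho_Z\le\rho_V$. Hence some $S_i$ meets $Z$ and satisfies

$$w(S_i\cap Z,\,Z\setminus S_i)\le\frac{\rho_V(S_i\cap Z)}{2J}.$$

Starting from $Z=Z_0$, make such a set $S_i\cap Z$ a cluster, remove it from $Z$, and repeat. The clusters are admissible and disjoint. By (6), the weight between them is at most $\rho_V(V)/(2J)=\sum_i\partial(S_i)/J\le6\alpha$. Adding $\partial(Z_0)$ gives the bound $12\alpha$. ∎

### 3.4 Proof of the Approximation Guarantees

*Proof of Part (b) of Theorem 1.* The case $\mathrm{OPT}=0$ is solved by computing connected components. Otherwise, the heaviest edge $e$ cut by an optimal partition satisfies $w_e\le\mathrm{OPT}\le n^2w_e$. By trying the polynomially many values $2^jw_e$ with $e\in E$ and $0\le j\le\lceil2\log_2n\rceil$, we may assume that we know some $\kappa\in[\mathrm{OPT},2\,\mathrm{OPT}]$.

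Contract all edges heavier than $\kappa$. No optimal partition cuts such an edge. Then add $\kappa/n^2$ to the weight of every pair, and divide all weights by $2\kappa$. The new graph is normalized, has at most $k$ terminals, and has optimum at most $1$.

Lemmas 10 and 11 give a multicut of cost at most $60\beta$ in the new graph. In the original graph its cost is at most $120\beta\kappa\le240\beta\cdot\mathrm{OPT}$.

We abandon a value of $\kappa$ if the contraction merges a demand pair or if the procedure of Lemma 10 fails to return a set as stated. We output the cheapest multicut found. The total time is $K^{O(K)}\mathrm{poly}(n)$. ∎

*Proof of Corollary 2.* For item 1, take $r=\Theta(1/\varepsilon^2)$.

For item 2, take $r=c\ln k$, where the constant $c\in(0,1]$ satisfies $Cc\ln(e/c)\le\gamma/2$. Then $K\le k^{\gamma/2}$.

The first claim of item 3 is item 2 with a sufficiently small $\gamma$. For the second claim, take

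$$r=\min\Big\{\ln k,\ \frac{\ln\ln n}{2C\ln(e\ln k)}\Big\}.$$

Then $r\to\infty$ and $K\le\sqrt{\ln n}$, so the ratio is $o(\log k)$ and the time is polynomial.

For Correlation Clustering we use the reduction of [DEFI06]. Keep the positive edges. Replace each negative edge $uv$ by a new node $v'$, an edge $uv'$ of the same weight, and the demand pair $\{v',v\}$. A clustering gives a multicut of equal cost: isolate $v'$ if $u$ and $v$ share a cluster, and put $v'$ with $u$ otherwise. Conversely, restricting a multicut to the original nodes gives a clustering of no larger cost. The new instance has at most $n^2$ nodes, so items 1 and 2 apply after halving $\varepsilon$ and $\gamma$. ∎

## 4 Open Problems

The main question left open is whether Multicut has a polynomial time $o(\log n)$-approximation when $k=n^{\Omega(1)}$. The only superpolynomial step of our algorithm is the enumeration in Lemma 9. It lists a net of the whole eigenspace, although only indicator vectors of cheap cuts are needed. A smaller list for these vectors would improve the running time directly.

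A second question is whether subexponential time allows a ratio of $o(\sqrt{\log n})$. Our method loses a factor $\sqrt{\log k}$ in Lemma 3, regardless of the dimension.
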